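\documentclass{amsart}
\usepackage{amssymb,mathrsfs,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}

\begin{document}

\title[From $4$ to $1$: Tracy--Widom phases of anomalous spreading]{From $4$ to $1$: Tracy--Widom phases between normal and anomalous spreading in a white noise environment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
When a two-type reducible branching Brownian motion passes from normal to anomalous spreading, the coefficient of its logarithmic correction takes the values $3$, $1$, $0$. We determine what becomes of this transition in the coupled F-KPP system when the growth rates are perturbed by space-time white noise of arbitrary strength. The front fluctuates on the scale $t^{1/3}$, and the double jump becomes a change of limit law: Tracy--Widom GSE for normal spreading, GUE on the boundary, and a sum of two independent GOE variables for anomalous spreading.

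We find the limit law on the whole phase diagram, for parameters depending on the time horizon in any convergent way. This includes the intermediate phases, and two regimes governed by a variational problem for two directed landscapes. For any finite number of types and almost all parameters, only the GSE and the double GOE laws occur.
\end{abstract}

\maketitle

\section{Introduction and main results}

The front of the F-KPP equation, like the maximum of branching Brownian motion (BBM), lies at $vt-\frac{3}{2\theta}\log t+O(1)$, where $\theta$ is the decay rate of the critical wave \cite{Bra}. Reducible systems, in which one type feeds another and receives nothing in return, behave differently. Weinberger, Lewis and Li \cite{WLL} and Biggins \cite{Big} found that they can spread strictly faster than each type alone. This is called \emph{anomalous spreading}; see \cite{Hol,Sta} for further results on the equations.

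For two-type BBM the finer picture is due to Belloum and Mallein \cite{BM}, Belloum \cite{Bel}, and Ma and Ren \cite{MR1}. The number $3$ above becomes $1$ on the boundary of the anomalous region and $0$ inside it. In \cite{MR2}, which is our starting point, Ma and Ren resolved this double jump by letting the parameters depend on the time horizon.

These results concern a homogeneous environment. If the environment is random in time only or in space only, the maximum of a one-type system has Gaussian fluctuations of order $\sqrt t$ under suitable assumptions \cite{MM,CD}. For a single equation with space-time noise, it was predicted in \cite{REvS,TRCvS} that the front belongs to the Kardar--Parisi--Zhang (KPZ) class. Fluctuations of that size hide every logarithm. One is led to ask whether the phases of a reducible system can still be told apart beyond their speeds.

We show that they can, and we find the limit law in every phase. The coefficients $3,1,0$ are replaced by the Dyson indices $4,2,1$. We know of no earlier limit law for anomalous spreading in such an environment.

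\subsection{Reducible F-KPP systems in a white noise environment}
We study the It\^o system
\begin{equation}\label{eq-system}
\partial_s u_i=\frac{\sigma_i^2}{2}\partial_x^2u_i+\lambda_iu_i-u_i^2+\sum_{j>i}\mu_{ij}u_j+\kappa_iu_i\xi_i,\qquad 1\le i\le k,\quad x\in\R .
\end{equation}
Here $\sigma_i,\kappa_i>0$ and $\mu_{ij}\ge0$. The $\xi_i$ are jointly Gaussian space-time white noises with a constant correlation matrix. They may, for instance, be independent or all equal. The initial data are deterministic, continuous, nonnegative and compactly supported, and none vanishes identically.

Write $i\preceq j$ if $i=j$ or there is a chain $i=i_1,\dots,i_n=j$ with all $\mu_{i_mi_{m+1}}>0$. We assume that $1\preceq j$ for all $j$, and that the effective growth rates
\[
\beta_i:=\lambda_i-\frac{\kappa_i^4}{24\sigma_i^2}
\]
are positive. The \emph{front} is
\[
M_t:=\sup\{x:u_1(t,x)\ge\delta\}.
\]
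All our results hold for each fixed $\delta\in(0,\delta_0]$, where $\delta_0>0$ depends only on the (limiting) coefficients.

Let $v_i=\sqrt{2\beta_i\sigma_i^2}$. For $c\ge v_i$ let
\[
\theta_i^\pm(c)=\sigma_i^{-2}\Big(c\pm\sqrt{c^2-v_i^2}\Big)
\]
be the roots of $\beta_i+\sigma_i^2\theta^2/2=c\theta$. The spreading speed will be
\begin{equation}\label{eq-speed}
v^*:=\min\big\{c\ge\max_iv_i:\ \theta_i^-(c)\le\theta_j^+(c)\text{ whenever }i\preceq j\big\},
\end{equation}
which is the speed of \cite{Big} for the rates $\beta_i$. Set
\[
d_i=\sqrt{(v^*)^2-v_i^2},\qquad g_i=\big(\kappa_i^4/(2\sigma_i^2)\big)^{1/3}.
\]

For $k=2$ we normalize $(\beta_1,\sigma_1^2)=(\beta,\sigma^2)$ and $(\beta_2,\sigma_2^2)=(1,1)$. Without noise, \eqref{eq-system} then has the same linearization at the leading edge as the F-KPP system of two-type BBM. Put
\[
\theta_1=\theta_1^-(v^*),\qquad\theta_2=\theta_2^+(v^*),\qquad D=\theta_2-\theta_1 .
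\]
The numbers $d_1,d_2,D$ are nonnegative and continuous in $(\beta,\sigma^2)$. Minimality in \eqref{eq-speed} gives
\begin{equation}\label{eq-product}
d_1d_2D=0 .
\end{equation}
The regions $\mathscr C_I$, $\mathscr C_{II}$, $\mathscr C_{III}$ of \cite{BM,MR2} are those where, respectively, only $d_1$, only $d_2$, only $D$ vanishes. The anomalous region is
\[
\mathscr C_{III}=\{\beta>1,\ 2-\beta<\sigma^2<\beta/(2\beta-1)\}.
\]
Exactly two of the three numbers vanish on the boundary curves $\mathscr B_{I,II}$, $\mathscr B_{I,III}$, $\mathscr B_{II,III}$, and all three vanish at $(1,1)$.

\subsection{The directed landscape above a wall}
Let $\cL(r,z;r',z')$, $r<r'$, be the directed landscape \cite{DOV}, with time written first. Let $\chi_1,\chi_2,\chi_4$ have the GOE, GUE and GSE Tracy--Widom laws, normalized as in \cite{BBCS}, and let $\chi_1'$ be an independent copy of $\chi_1$. To type $i$ we attach a copy $\cL_i$ of $\cL$ and the field
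\[
\cH_i(r,z;r',z')=g_i\,\cL_i\Big(r,\frac{z}{\sigma_i\sqrt{2g_i}};r',\frac{z'}{\sigma_i\sqrt{2g_i}}\Big).
\]
The length $|\pi|_i$ of a continuous path $\pi:[0,r]\to\R$ is the infimum of $\sum_l\cH_i(r_{l-1},\pi(r_{l-1});r_l,\pi(r_l))$ over all partitions of $[0,r]$. Given a slope $\alpha_i\in[0,\infty]$, define
\begin{equation}\label{eq-W}
\cW_i(r,z)=\sup\big\{|\pi|_i:\ \pi(0)=0,\ \pi(r)=z,\ \pi(r')\ge-\alpha_ir'\text{ for }0<r'\le r\big\}.
\end{equation}
We set $\cW_i(0,0)=0$ and $\cW_i(0,z)=-\infty$ for $z\neq0$. If $\alpha_i=\infty$ there is no wall, and $\cW_i(r,z)=\cH_i(0,0;r,z)$ because geodesics exist.

\subsection{Main results}

\begin{theorem}\label{thm-fixed}
Let $k=2$. If $(\beta,\sigma^2)\in\mathscr B_{I,II}\cup\{(1,1)\}$, assume that $\xi_1,\xi_2$ are independent. Then $t^{-1/3}(M_t-v^*t)$ converges in law to the variable given in Table~\ref{tab}.
\end{theorem}

\begin{table}[ht]
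\centering
\renewcommand{\arraystretch}{1.5}
\begin{tabular}{|l|c|l|}
\hline
Regime & BBM & Limit of $t^{-1/3}(M_t-v^*t)$\\
\hline
$\mathscr C_I$ & $3$ & $(g_1/\theta_1)\chi_4$\\
$\mathscr B_{I,III}$ & $1$ & $(g_1/\theta_1)\chi_2$\\
$\mathscr C_{III}$ & $0$ & $2^{-2/3}\theta_1^{-1}\big(g_1(p^*)^{1/3}\chi_1+g_2(1-p^*)^{1/3}\chi_1'\big)$\\
$\mathscr B_{II,III}$ & $1$ & $(g_2/\theta_2)\chi_2$\\
$\mathscr C_{II}$ & $3$ & $(g_2/\theta_2)\chi_4$\\
$\mathscr B_{I,II}$ & $3$ & $\sup_{0\le r\le1}\{\cW_1(r,0)/\theta_1+\cW_2(1-r,0)/\theta_2\}$\\
$(1,1)$ & $1$ & $2^{-1/2}\sup_{0\le r\le1,\,x\ge0}\{\cW_1(r,x)+\cW_2(1-r,x)\}$\\
\hline
\end{tabular}
\medskip
\caption{Here $p^*=d_2/(d_1+d_2)$. In the last two rows $\alpha_1=\alpha_2=0$ and $\cL_1,\cL_2$ are independent. The middle column recalls the coefficient of $-\frac1{2\theta}\log t$ for two-type BBM without noise.}\label{tab}
\end{table}

The next theorem contains the first and gives all intermediate phases. As in \cite{MR2}, for each horizon $t$ we run the system on $[0,t]$ with parameters $(\beta_t,\sigma_t^2)$. The initial data, $\kappa_i$ and $\mu_{12}$ stay fixed. We use the convention $\infty\cdot0=0$.

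\begin{theorem}\label{thm-window}
Let $k=2$ and $(\beta_t,\sigma_t^2)\to(\beta,\sigma^2)\in(0,\infty)^2$. Suppose that
\[
t^{1/3}(d_{1,t},d_{2,t},D_t)\longrightarrow(\alpha_1,\alpha_2,\alpha_3)\in[0,\infty]^3 .
\]
Then $t^{-1/3}(M_t-v_t^*t)$ converges in law to the following finite variable $\Xi$.
\begin{enumerate}[(i)]
\item If $\alpha_1,\alpha_2<\infty$, assume that $\xi_1,\xi_2$ are independent. Then, with independent $\cL_1,\cL_2$,
\[
\Xi=\sup_{0\le r\le1,\ x\ge0}\Big\{\frac{\cW_1(r,x-\alpha_1r)}{\theta_1}+\frac{\cW_2(1-r,x-\alpha_2(1-r))}{\theta_2}-\frac{\alpha_3x}{\theta_1}\Big\}.
\]
\item If $\alpha_i<\infty=\alpha_{3-i}$ for some $i\in\{1,2\}$, then
\[
\Xi=\sup_{x\ge0}\Big\{\frac{\cW_i(1,x-\alpha_i)}{\theta_i}-\frac{\alpha_3x}{\theta_1}\Big\}.
\]
\item If $\alpha_1=\alpha_2=\infty$, assume that $d_{2,t}/(d_{1,t}+d_{2,t})\to p^*\in[0,1]$. Then
\[
\Xi=2^{-2/3}\theta_1^{-1}\big(g_1(p^*)^{1/3}\chi_1+g_2(1-p^*)^{1/3}\chi_1'\big).
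\]
\end{enumerate}
\end{theorem}

\begin{remark}
The theorem also holds along sequences $t_n\to\infty$. Every convergent family of parameters has a subsequence along which the required limits exist, so for independent noises the list of limit laws is complete.

For an example, let $(\beta,\sigma^2)\in\mathscr B_{II,III}$ and $\beta_t+\sigma_t^2=2+\sqrt2(1-\sigma^2)wt^{-1/3}$. Then $(\alpha_1,\alpha_2,\alpha_3)=(\infty,w_+,w_-)$. By shear invariance of $\cL$,
\[
\sqrt2\,\Xi\overset{law}{=}\sup_{x\ge0}\{\cW_2(1,x)+wx\}-\tfrac12w_+^2 ,
\]
where the wall on the right has slope $0$. A diagonal argument shows that this law is continuous in $w\in[-\infty,\infty]$. It passes from GSE at $-\infty$ through GUE at $0$ to GOE at $+\infty$. The critical exponents $h=1/2$ and $h=1$ for the approximations in \cite{MR2} become $1/3$ and $2/3$.
\end{remark}

For general $k$, call a pair $i\preceq j$ \emph{critical} if $\theta_i^-(v^*)=\theta_j^+(v^*)$. There is always at least one.

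\begin{theorem}\label{thm-many}
Fix $k$ and $(\mu_{ij})$. For Lebesgue almost every $(\beta_l,\sigma_l^2)_{l\le k}$ there is exactly one critical pair $(i,j)$. Whenever this is so, $t^{-1/3}(M_t-v^*t)$ converges in law to
\[
\frac{g_i}{\theta}\chi_4\quad\text{if }i=j,\qquad\qquad
\frac{g_id_j^{1/3}\chi_1+g_jd_i^{1/3}\chi_1'}{2^{2/3}\theta\,(d_i+d_j)^{1/3}}\quad\text{if }i\ne j,
\]
where $\theta=\theta_i^-(v^*)$.
\end{theorem}

\textbf{Outline.} Section 2 collects the estimates we need. Section 3 bounds the front from above by a linear problem with a wall. Section 4 shows that the nonlinear system can follow any path above that wall. Section 5 proves the theorems. Two lemmas are proved in the appendices.

\textbf{Notation convention.} Space-time points are written $p=(s,x)$ and $q=(s',y)$, with $\tau=s'-s>0$ and $p+a=(s,x+a)$. The centered Gaussian density of variance $v$ is $\varphi_v$. Constants $C$ may change from line to line and do not depend on $t$. We drop the subscript $t$ from the parameters.

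\subsection{Discussion of our results}
This subsection is heuristic. The terms $-u_i^2$ act like an absorbing wall on the line $x=v^*s$. For one deterministic equation this idea underlies \cite{HNRR}, and for one noisy equation it appears in \cite{REvS}. The mass at the front is carried first by $u_2$, which leaves the wall at speed $d_2$, and then by $u_1$, which returns at speed $d_1$. Changing type at distance $x$ from the wall costs a factor $e^{-Dx}$.

In the normal regimes a single polymer has both ends pinned to the wall. On $\mathscr B_{I,III}$ and $\mathscr B_{II,III}$ the other type releases one end at no cost. In $\mathscr C_{III}$ two polymers leave the wall in different directions. The time and place of their junction provide two free coordinates, so each polymer optimizes its endpoint separately.

Without noise the three partition functions have orders $t^{-3/2}$, $t^{-1/2}$ and $1$, which explains $3,1,0$. With noise the same geometries give GSE, GUE and GOE, as Baik and Rains found for last passage percolation \cite{BR}; see also the prediction \cite{GLD} for a continuum polymer with a hard wall. On $\mathscr B_{I,II}$ the change of type takes place at the random front of $u_2$. Saturation then matters at leading order, and this produces the two different weights $1/\theta_1$ and $1/\theta_2$.

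Our theorems concern the system \eqref{eq-system}. We do not prove a corresponding statement for the maximum of a particle system.

\section{Preliminary results}

\subsection{Stochastic heat equation estimates}
Write the Green's function of $\partial_sZ=\frac12\partial_x^2Z+Z\xi$ as $e^{-\tau/24+h(p;q)}\varphi_\tau(y-x)$. We use the following known facts.
\begin{enumerate}
\item[(H1)] \cite[Sections 2 and 3]{AJRS} The field $h$ is continuous, and the Chapman--Kolmogorov equation holds for all points simultaneously. The variable $h(p;q)$ depends only on the noise in $[s,s']\times\R$. Translations, shears and reflections of the noise act on $h$ by the same changes of variables, and so preserve its law. For some $C$ and all $R\ge1$,
\[
\E\sup\{e^{|h(p;q)|}:0\le s<s'\le5,\ |x|,|y|\le R\}\le CR^C .
\]
\item[(H2)] \cite{CG1,CG2} For every $n$, $\sup_{\tau\ge1}\E|\tau^{-1/3}h(0,0;\tau,0)|^n<\infty$.
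\item[(H3)] \cite{Wu} As $T\to\infty$, in law and locally uniformly on $\{r<r'\}$,
\[
(2/T)^{1/3}h(Tr,2^{1/3}T^{2/3}z;Tr',2^{1/3}T^{2/3}z')-\frac{(z'-z)^2}{r'-r}\longrightarrow\cL(r,z;r',z').
\]
\end{enumerate}
By scaling, the Green's function of $\partial_sZ=\frac{\sigma_i^2}{2}\partial_x^2Z+\lambda_iZ+\kappa_iZ\xi_i$ is
\[
Z_i(p;q)=e^{\beta_i\tau+h_i(p;q)}\varphi_{\sigma_i^2\tau}(y-x).
\]
Here $h_i$ is a copy of $h$ in the variables $(\nu_is,\sqrt{\nu_i}\,x/\sigma_i)$, with $\nu_i=\kappa_i^4/\sigma_i^2$.

The next lemma, proved in Appendix \ref{app-A}, controls all pairs of points at once. Put
\[
\omega_T(\tau)=T^{1/3}\big((\tau\vee1)/T\big)^{3/10}.
\]

\begin{lemma}\label{lem-shape}
For $T\ge1$ let $K_T$ be the least number $\ge1$ such that
\begin{equation}\label{eq-shape}
|h_i(p;q)|\le K_T\,\omega_T(\tau)\big(1+(|x|+|y|)T^{-2/3}\big)^{1/30}
\end{equation}
for all $0\le s<s'\le T$ and $x,y\in\R$. Every moment of $K_T$ is bounded uniformly in $T$, and locally uniformly in the parameters.
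\end{lemma}

By (H1) the lemma also holds in any translated or sheared frame. Since $\tau\omega_T(\tau)\le T^{4/3}$, Young's inequality gives
\begin{equation}\label{eq-gauss}
|h_i(p;q)|\le C_RK_T^2\,\omega_T(\tau)+\frac{(y-x)^2}{4\sigma_i^2\tau}\qquad\text{if }|x|\wedge|y|\le RT^{2/3}.
\end{equation}

\subsection{The moving frame and a comparison lemma}
From now on positions are measured from the wall: $(s,x)$ stands for the original point $(s,v^*s+x)$. The front $M_t$ keeps its original meaning. Fix numbers
\begin{equation}\label{eq-theta}
\theta_i\in[\theta_i^-(v^*),\theta_i^+(v^*)]\quad\text{with}\quad\theta_i\le\theta_j\text{ whenever }i\preceq j .
\end{equation}
For $k=2$ we take those of the introduction. Completing the square gives $Z_i(p;q)=e^{-\theta_i(y-x)}G_i(p;q)$, where
\begin{equation}\label{eq-G}
G_i(p;q)=e^{-\gamma_i\tau+h_i(p;q)}\varphi_{\sigma_i^2\tau}(y-x-b_i\tau),
\end{equation}
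$b_i=\sigma_i^2\theta_i-v^*$ and $\gamma_i=v^*\theta_i-\beta_i-\sigma_i^2\theta_i^2/2\ge0$.

Let $Z^i_{s,s'}$ be the integral operator with kernel $Z_i$. If $-u^2$ is replaced by $-u(|u|\wedge n)$, then \eqref{eq-system} has a unique solution, which is nonnegative \cite{Shi}. It lies below the solution of the linear system. That solution has finite moments and, by (H1), is almost surely bounded on $[0,t]\times\R$. The truncation can therefore be removed. Uniqueness for the linear equation and the stochastic Fubini theorem give, for all integers $\Lambda\ge0$ and all $s<s'$,
\begin{equation}\label{eq-mild}
u_i(s')=e^{-\Lambda\tau}Z^i_{s,s'}u_i(s)+\int_s^{s'}e^{-\Lambda(s'-a)}Z^i_{a,s'}\Big[\Lambda u_i-u_i^2+\sum_j\mu_{ij}u_j\Big](a)\dif a .
\end{equation}

\begin{lemma}\label{lem-comp}
Almost surely the following holds. Let $0\le f_0\le u_i(s)$ and $0\le f_1\le\sum_j\mu_{ij}u_j$, and put
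\[
\psi(a)=Z^i_{s,a}f_0+\int_s^aZ^i_{a',a}f_1(a')\dif a' .
\]
If $\psi\le m$ on $[s,s']\times\R$, then $u_i(a)\ge e^{-m(a-s)}\psi(a)$ for $a\in[s,s']$.
\end{lemma}

\begin{proof}
Take an integer $\Lambda\ge2\max\{m,\sup_{[s,s']\times\R}u_i\}$. The function $\Phi(u)=\Lambda u-u^2$ is increasing and $\Lambda$-Lipschitz on $[0,\Lambda/2]$. The function $\underline u(a)=e^{-m(a-s)}\psi(a)$ satisfies \eqref{eq-mild} with initial value $f_0$ and with the bracket replaced by
\[
(\Lambda-m)\underline u+e^{-m(a-s)}f_1\le\Phi(\underline u)+\sum_j\mu_{ij}u_j .
\]
Hence $\Delta=(\underline u-u_i)_+$ satisfies $\Delta(a)\le\Lambda\int_s^aZ^i_{a',a}\Delta(a')\dif a'$. We have $\Delta\le\psi$ and $Z^i_{a',a}\psi(a')\le\psi(a)$. Iterating gives $\Delta\le\psi\,(\Lambda\tau)^n/n!$ for every $n$, so $\Delta=0$.
\end{proof}

We measure the size of the solution near $p=(s,x)$ by
\[
U_i(p)=\log\Big(1\wedge\min_{0\le a\le1}u_i(p+a)\Big),\qquad F_i(p)=U_i(p)+\theta_ix\le\theta_ix .
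\]

\begin{lemma}\label{lem-good}
There are a constant $C$ and events $\mathcal G_t$ with $\P(\mathcal G_t)\to1$ on which, for all $i$:
\begin{enumerate}[(i)]
\item $u_i(s,x)\le(t+|x|)^C$ for $s\le t$ and $x\in\R$;
\item $U_i(1,0)\ge-C\log t$;
\item $U_i(s+3,x)\ge U_j(s,x)-C\log t$ if $\mu_{ij}>0$, $s\le t-3$ and $|x|\le t^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply (H1) with $R=2^mt$ and take a union bound over $m$ and over integer time shifts. With probability tending to one,
\begin{equation}\label{eq-local}
e^{|h_i(p;q)|}\le(t+|x|+|y|)^C\qquad\text{for }0\le s<s'\le t,\ \tau\le4 .
\end{equation}
Since $\lambda_iu-u^2\le C-u$, taking expectations in \eqref{eq-system} gives $\sup\E u_i\le C$, by downward induction on $i$. So, with probability tending to one, also
\[
\sum_{n\le t}\int u_i(n,x)(1+x^2)^{-1}\dif x\le t^2 .
\]
Let $\mathcal G_t$ be the event that both bounds hold for all $i$.

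For (i) at time $s'$, use \eqref{eq-mild} with $\Lambda=0$ and drop $-u_i^2$. Start from an integer time in $[s'-2,s'-1]$, or from $0$ if $s'<2$. The two bounds and downward induction give the claim.

For (iii), apply Lemma \ref{lem-comp} to $u_j$ with $f_0=t^{-C}e^{U_j(s,x)}1_{[x,x+1]}$ and $f_1=0$. By \eqref{eq-local} we may take $m=1$ if $C$ is large. This gives $u_j\ge t^{-C'}e^{U_j(s,x)}$ on $[s+1,s+2]\times[x,x+1]$. Now apply the lemma to $u_i$, with $f_0=0$ and with $f_1$ equal to $t^{-C''}e^{U_j(s,x)}$ on this square and $0$ elsewhere. Part (ii) follows in the same way from $f_0=t^{-C}u_i(0)$.
\end{proof}

\subsection{Scaled coordinates and a coupling}\label{sec-coupling}
Call type $i$ \emph{active} if $\gamma_i=0$. It is then \emph{outgoing} if $b_i=d_i$ and \emph{returning} if $b_i=-d_i$. If $d_i=0$ we choose one of the two labels. For $k=2$, type $2$ is outgoing and type $1$ is returning.

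Let $a_i=t^{1/3}d_i\to\alpha_i$. The \emph{scaled coordinates} of $(s,x)$ for an active type $i$ are
\[
r=\begin{cases}s/t&\text{if $i$ is outgoing},\\1-s/t&\text{if $i$ is returning},\end{cases}
\qquad z=t^{-2/3}x-a_ir .
\]
The wall is $z=-a_ir$, and $z(q)-z(p)=t^{-2/3}(y-x-b_i\tau)$. For two points with scaled coordinates $(r,z)$ and $(r',z')$, $r<r'$, let
\[
\cH_i^t(r,z;r',z')=t^{-1/3}h_i-\frac{(z'-z)^2}{2\sigma_i^2(r'-r)},
\]
where $h_i$ is evaluated between these points in their original time order. By (H1) and (H3), $\cH_i^t\to\cH_i$ in law.

Let $K^t$ be the largest over $i$ of the constants in Lemma \ref{lem-shape} for $T=t$. We use the spatial coordinate $t^{2/3}z$ for active types and $x$ for the others. The family $K^t$ is tight.

It suffices to prove our theorems along a subsequence of any given sequence $t\to\infty$. By Skorokhod's theorem we may therefore assume that, almost surely,
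\[
\cH_i^t\to\cH_i\text{ locally uniformly},\qquad K^t\to K<\infty,\qquad\mathcal G_t\text{ holds for large }t .
\]
\emph{We work in this coupling in Sections 3--5, except in Lemma \ref{lem-recover}. Constants may depend on $K$.} The joint law of the $\cH_i$ is invariant under a common translation in $z$, since this corresponds to a translation of the noises.

Passing to the limit in \eqref{eq-shape} gives
\begin{equation}\label{eq-limit-shape}
\Big|\cH_i(r,z;r',z')+\frac{(z'-z)^2}{2\sigma_i^2(r'-r)}\Big|\le K(r'-r)^{3/10}(1+|z|+|z'|)^{1/30}.
\end{equation}
Suppose that $|\pi(0)|\le1$ and that the sum of $\cH_i$ along $\pi$ over the times $0\le r'<r''\le r$ is at least $-R$. By \eqref{eq-limit-shape} the sum $Q$ of the parabolic terms satisfies $Q\le R+C(1+\sqrt Q)^{1/30}$. Therefore
\begin{equation}\label{eq-holder}
|\pi(r'')-\pi(r')|\le C_R\sqrt{r''-r'} .
\end{equation}

Finally we record the laws that will appear. The proof is in Appendix \ref{app-B}.

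\begin{lemma}\label{lem-laws}
If $\alpha_i=0$, then $\cW_i(1,0)\overset{law}=g_i\chi_4$ and $\sup_{z\ge0}\cW_i(1,z)\overset{law}=g_i\chi_2$. If $\alpha_i=\infty$, then $\sup_z\cW_i(r,z)\overset{law}=2^{-2/3}g_ir^{1/3}\chi_1$.
\end{lemma}

\section{Bounding the front from above}

Let $L=\sqrt t$. Let $\mathcal D=2^{-N}t\,\mathbb Z$, where $2^N\le t<2^{N+1}$. Expand $G_i(p;q)$ by the Chapman--Kolmogorov equation at the times in $\mathcal D\cap(s,s')$, and restrict each intermediate position to $[-L,\infty)$. Call the result $G_i^\dagger(p;q)$, and put $\widehat G_i=\sqrt\tau\,G_i^\dagger$. Define
\begin{equation}\label{eq-S}
S_i(q)=\sup\Big\{\sum_{m=1}^n\frac{\log\widehat G_{i_m}(p_m;p_{m-1})}{\theta_{i_m}}-\sum_{m=1}^{n-1}\frac{\theta_{i_{m+1}}-\theta_{i_m}}{\theta_{i_m}}(x_m-L)_+\Big\}.
\end{equation}
The supremum is over chains $i=i_1,\dots,i_n$ with $\mu_{i_mi_{m+1}}>0$ and over points $p_m=(s_m,x_m)$ with $p_0=q$ and $s_0>\dots>s_n=0$. We require $x_m\in[-L,kt^2]$ for $0<m<n$, and $x_n\in\operatorname{supp}u_{i_n}(0,\cdot)$. Let
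\[
S^t=\sup_{|y|\le L}S_1(t,y).
\]

\begin{proposition}\label{prop-upper}
For large $t$, $\ M_t-v^*t\le\max\{S^t,-L/C\}+C\log t$.
\end{proposition}

\begin{proof}
Put $V_i(s,x)=e^{\theta_ix}u_i(s,x)$. Dropping $-u_i^2$ in \eqref{eq-mild} shows that $V_i$ is a subsolution for the kernel $G_i$ with source $\sum_j\mu_{ij}e^{\theta_ix}u_j$.

\emph{Step 1: a rough bound.} By \eqref{eq-shape},
\begin{equation}\label{eq-crude-h}
|h_i(p;q)|\le Ct^{2/45}\omega_t(\tau)\big(1+(|x|+|y|)t^{-2}\big).
\end{equation}
Since $\frac13+\frac2{45}<\frac25$, for large $t$ this yields
\begin{equation}\label{eq-crude-G}
G_i(p;q)\le\exp\{t^{2/5}(1+|y|t^{-2})\}\,\varphi_{2\sigma_i^2\tau}(y-x-b_i\tau).
\end{equation}
Let $\mu_{ij}>0$. Then $e^{\theta_ix}u_j\le V_j$ for $x\ge0$ by \eqref{eq-theta}, and $e^{\theta_ix}u_j\le t^C$ for $x<0$ by Lemma \ref{lem-good}(i). Downward induction gives, for all $s'\le t$ and $y\in\R$,
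\begin{equation}\label{eq-crude-V}
V_i(s',y)\le\exp\{Ct^{2/5}(1+|y|t^{-2})\}.
\end{equation}
In particular $\sup_{y\ge L}u_1(t,y)\to0$.

\emph{Step 2: saturation of the source.} By \eqref{eq-crude-V} and Lemma \ref{lem-good}(i), we have $u_j(s,x)\le t^Ce^{-\theta_j(x-L)_+}$ for $|x|\le kt^2$. With $\rho=\theta_i/\theta_j\le1$, it follows that on this range
\begin{equation}\label{eq-source}
e^{\theta_ix}u_j=V_j^\rho\,u_j^{1-\rho}\le t^C\,V_j^\rho\,e^{-(\theta_j-\theta_i)(x-L)_+}.
\end{equation}

\emph{Step 3: inserting the wall.} At each time in $\mathcal D$, split $V_i$ into its parts on $[-L,\infty)$ and $(-\infty,-L)$, and expand only the first part further. This gives
\begin{align*}
V_i(q)\le{}&\int G_i^\dagger(0,x;q)V_i(0,x)\dif x+\sum_j\mu_{ij}\int_0^{s'}\!\!\int G_i^\dagger(s,x;q)e^{\theta_ix}u_j(s,x)\dif x\dif s\\
&+\sum_{s\in\mathcal D\cap(0,s')}\int_{-\infty}^{-L}G_i(s,x;q)V_i(s,x)\dif x .
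\end{align*}
Let $-L\le y\le it^2$. By Lemma \ref{lem-good}(i) and \eqref{eq-crude-G}, the last sum is at most $e^{-L/C}$. So is the contribution of the source from $x<-L$. The contribution from $x>jt^2$ is smaller still, by the Gaussian factor in \eqref{eq-crude-G}.

On the remaining range use \eqref{eq-source} and $\int_0^{s'}(s(s'-s))^{-1/2}\dif s=\pi$. Downward induction on $i$ then gives
\[
V_i(q)\le t^C(s')^{-1/2}e^{\theta_iS_i(q)}+e^{-L/C}\qquad(0<s'\le t,\ -L\le y\le it^2).
\]
If $|y|\le L$ and $u_1(t,y)\ge\delta$, then $V_1(t,y)\ge\delta e^{\theta_1y}$. Together with Step 1 this proves the claim.
\end{proof}

\begin{lemma}\label{lem-limsup}
Let $i$ be active. Evaluate $\widehat G_i$ between two points with scaled coordinates $(r_t',z_t')\to(0,0)$ and $(r_t,z_t)$, where $r_t'<r_t$. Then:
\begin{enumerate}[(i)]
\item $t^{-1/3}\log\widehat G_i\le C-z_t^2/C$ for large $t$;
\item if $(r_t,z_t)\to(r,z)$, then $\limsup t^{-1/3}\log\widehat G_i\le\cW_i(r,z)$.
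\end{enumerate}
\end{lemma}

\begin{proof}
Part (i), and part (ii) for $r=0$, follow from $G_i^\dagger\le G_i$ and \eqref{eq-shape}. Let $r>0$, and suppose that the upper limit $w$ is finite.

Fix $n$, and keep only the restrictions at the scaled times in $2^{-n}\mathbb Z\cap(0,r)$. This bounds $G_i^\dagger$ by an integral of fixed dimension. By \eqref{eq-shape}, its integrand is at most $\exp\{t^{1/3}(C-|\mathbf z|^2/C)\}$, where $\mathbf z$ is the vector of scaled positions. Laplace's method applies because $\cH_i^t\to\cH_i$ locally uniformly and $Lt^{-2/3}\to0$. It gives values $\pi_n(r')\ge-\alpha_ir'$ at these times, with $\pi_n(0)=0$ and $\pi_n(r)=z$, along which the sum of $\cH_i$ is at least $w$.

By the reverse triangle inequality for $\cH_i$, every coarser sum is also at least $w$. By \eqref{eq-holder}, a subsequence of $\pi_n$ converges to a continuous path $\pi$ that is admissible in \eqref{eq-W}. Its sums over dyadic partitions are at least $w$. By continuity of $\cH_i$, so are its sums over all partitions. Hence $|\pi|_i\ge w$.
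\end{proof}

\section{Bounding the front from below}

In the first three statements we fix an active type and omit its index. Constants may depend on $K$ and $R$. We write $\omega=\omega_t$ and
\[
\underline G(p;q)=\min_{a,a'\in[0,1]}G(p+a;q+a').
\]

\subsection{Following a path above the wall}

\begin{lemma}\label{lem-step}
If $p,q$ have times in $[0,t]$, $\tau\ge1$ and $|z(p)|,|z(q)|\le R$, then
\begin{equation}\label{eq-step}
F(q)\ge\min\big\{F(p),\ \theta(x\wedge y)-C\tau^{1/3}\omega(\tau)\big\}+\log\underline G(p;q)-C .
\end{equation}
\end{lemma}

We call the second entry of the minimum the \emph{cap}.

\begin{proof}
Divide $[s,s']$ into $\lceil\tau\rceil$ equal parts. Consider the tube of horizontal radius $W=C_1\sqrt{\tau\omega(\tau)}$ around the segment $pq$. Since $\omega(\tau)\ge\tau^{1/3}$, we have $W\le C_1\tau^{1/3}\omega(\tau)\le C_1t^{2/3}$.

Let $p'=p+a$ and $q'=q+a'$ with $a,a'\in[0,1]$. At one division time, the fraction of $G(p';q')$ coming from positions outside the tube is at most
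\[
\mathbf E\big[e^{h(p';\zeta)+h(\zeta;q')-h(p';q')};\ |X|\ge W-1\big].
\]
Here $\zeta$ is the point of the segment $p'q'$ at that time, shifted by a centered Gaussian $X$ of variance at most $\sigma^2\tau/4$. The expectation is over $X$ only. As in \eqref{eq-gauss}, the exponent is at most $C\omega(\tau)+X^2/(4\sigma^2\tau)$. The fraction is therefore at most $C\exp\{C\omega(\tau)-W^2/(C\tau)\}$. If $C_1$ is large, these fractions add up to at most $1/2$.

Let $\phi$ be the minimum in \eqref{eq-step}. Start from $e^{\phi-\theta x}1_{[x,x+1]}\le u(s)$, evolve by $Z$, and multiply by the indicator of the tube at each interior division time. Call the result $\psi$. By \eqref{eq-gauss}, at time $s$ and just after each multiplication,
\[
\psi\le\exp\{\phi-\theta(x\wedge y-W-1)+C\omega(\tau)\}.
\]
Again by \eqref{eq-gauss}, its supremum grows by at most a factor $e^{C\omega(\tau)}$ before the next division time. Thus $\psi\le1/\tau$ throughout, provided the constant in the cap is large.

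Applying Lemma \ref{lem-comp} on each part gives $u(s')\ge e^{-1}\psi(s')$. By the tube estimate, $\psi(q')\ge\frac12e^{\phi-\theta(y+1)}\underline G(p;q)$. This proves \eqref{eq-step}.
\end{proof}

Near the wall the cap in \eqref{eq-step} is too low to be useful. The next lemma avoids it by bending the path away from the wall.

\begin{lemma}\label{lem-connect}
There are $C,\eta_1>0$ such that the following holds for large $t$. Suppose that $|z(p)|,|z(q)|\le R$, that $\sqrt t\le\tau\le\eta_1t$, and that
\[
\Gamma:=\frac{(y-x-b\tau)^2}{2\sigma^2\tau}\le Rt^{1/3}.
\]
Then
\[
F(q)\ge\min\{F(p)-\Gamma,\ \theta y\}-Ct^{1/3}(\tau/t)^{1/5}.
\]
\end{lemma}

\begin{proof}
Put $B(\tau')=t^{2/3}(\tau'/t)^{3/5}$, and choose $J$ with $1\le2^{-J}\tau<2$. Let $s=s_0<\dots<s_n=s'$ list the times $s$, $s'$, $s+2^{-j}\tau$ and $s'-2^{-j}\tau$, for $1\le j\le J$. Let $p_l=(s_l,x_l)$ lie at distance
\[
B_l=B\big((s_l-s)\wedge(s'-s_l)\big)
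\]
to the right of the segment $pq$. These points have $|z|\le R+1$. Set
\[
\tau_l=s_l-s_{l-1},\qquad e_l=B(\tau_l)^2/\tau_l=t^{1/3}(\tau_l/t)^{1/5}\ge\omega(\tau_l).
\]
Then $B_{l-1},B_l\le2B(\tau_l)$, and both are at least $B(\tau_l)$ if $1<l<n$. Also $\sum_le_l\le Ct^{1/3}(\tau/t)^{1/5}$.

Let $m=(y-x-b\tau)/\tau=O(t^{-1/12})$, and define
\[
f=\min\{F(p),\theta y+\Gamma\},\qquad f_l=f-\Gamma\frac{s_l-s}{\tau}-\frac{mB_l}{\sigma^2}.
\]
Expanding the square in \eqref{eq-G} and using \eqref{eq-shape} gives
\[
\log\underline G(p_{l-1};p_l)\ge f_l-f_{l-1}-Ce_l .
\]

We have $f\le\theta x$ and $f-\Gamma\le\theta y$. Interpolating linearly between these inequalities shows that the cap of step $l$ is at least
\[
f_{l-1}+\theta(B_{l-1}\wedge B_l)-\frac{|m|B_{l-1}}{\sigma^2}-\Gamma\frac{\tau_l}{\tau}-C\tau_l^{1/3}\omega(\tau_l).
\]
Moreover
\[
\Gamma\frac{\tau_l}{\tau}\le\frac{\Gamma}{B(\tau)}B(\tau_l)\le Rt^{-1/30}B(\tau_l),\qquad
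\tau_l^{1/3}\omega(\tau_l)\le\eta_1^{1/30}B(\tau_l).
\]
For small $\eta_1$ and large $t$, the cap is therefore at least $f_{l-1}$ when $1<l<n$. For $l\in\{1,n\}$ it is at least $f_{l-1}-Ct^{1/15}\ge f_{l-1}-Ce_l$.

Lemma \ref{lem-step} and induction give $F(p_l)\ge f_l-C\sum_{l'\le l}e_{l'}$. Since $f_n=f-\Gamma$, the proof is complete.
\end{proof}

For $\eta>0$, define $\cW^\eta$ as in \eqref{eq-W}, with paths from $(0,\eta)$ to $(r,z+\eta)$ that satisfy $\pi(r')\ge\eta-\alpha r'$.

\begin{proposition}\label{prop-lower}
There are $C,\eta_0>0$, depending only on $K$, $R$ and the coefficients, with the following property. Let $\eta\le\eta_0$ and $w:=\cW^\eta(r,z)\ge-R$. Let $p=p_t$ and $q=q_t$ have scaled coordinates converging to $(0,0)$ and $(r,z)$ if the type is outgoing, and to $(r,z)$ and $(0,0)$ if it is returning. If $r=0$, assume also that $\tau\ge\sqrt t$ and $y-x-b\tau=O(t^{1/3})$.

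If $F(p)\ge ft^{1/3}$ for a fixed real $f$ and all large $t$, then for all large $t$
\[
F(q)\ge\min\{(f+w)t^{1/3},\ \theta y\}-C\eta^{1/5}t^{1/3}.
\]
\end{proposition}

\begin{proof}
If $r=0$, then $w=0$ and $\Gamma=o(t^{1/3})$, and Lemma \ref{lem-connect} applies. If $0<r\le3\eta$, then \eqref{eq-limit-shape} gives $|z|\le C$ and
\[
\lim t^{-1/3}\Gamma=\frac{z^2}{2\sigma^2r}\le-w+C\eta^{3/10}.
\]
Again Lemma \ref{lem-connect} gives the claim.

Let $r>3\eta$, and choose an admissible path $\pi$ with $|\pi|\ge w-\eta$. It satisfies \eqref{eq-holder}. Fix a partition $\eta=r_1<\dots<r_n=r-\eta$. We join $p$ to $q$ through the points with scaled coordinates $(r_l,\pi(r_l))$, taken in their original time order.

These points have position $t^{2/3}(\pi(r_l)+ar_l)\ge\eta t^{2/3}/2$ for large $t$. If the mesh is small enough, the caps of all steps between them are at least $\theta\eta t^{2/3}/4$. Such caps do not affect a lower bound of order $t^{1/3}$. By Lemma \ref{lem-step}, these steps add to the lower bound on $t^{-1/3}F$ an amount converging to
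\begin{multline*}
\sum_{l=2}^n\cH(r_{l-1},\pi(r_{l-1});r_l,\pi(r_l))\\
\ge|\pi|-\cH(0,\eta;\eta,\pi(\eta))-\cH(r-\eta,\pi(r-\eta);r,z+\eta).
\end{multline*}

For the two end pieces we use Lemma \ref{lem-connect}. For the piece between $(0,0)$ and $(\eta,\pi(\eta))$, \eqref{eq-holder} and \eqref{eq-limit-shape} give
\[
\lim t^{-1/3}\Gamma=\frac{\pi(\eta)^2}{2\sigma^2\eta}\le\frac{(\pi(\eta)-\eta)^2}{2\sigma^2\eta}+C\sqrt\eta\le-\cH(0,\eta;\eta,\pi(\eta))+C\eta^{3/10}.
\]
This limit is at most $C$, so the lemma applies. The same estimate holds at the other end. Only the final piece has a relevant cap, namely $\theta y$. Adding the three contributions proves the claim.
\end{proof}

\subsection{Reaching a fixed level}

\begin{lemma}\label{lem-recover}
There is $\delta_0>0$ such that the following holds for $\delta\le\delta_0$. Let $y_t$ be deterministic, and let $T=T_t\le t$ be deterministic powers of two tending to infinity. Then
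\[
\P\big(U_1(t-T,y_t)\ge-\beta_1T/2,\ \ M_t<v^*(t-T)+y_t\big)\to0 .
\]
\end{lemma}

\begin{proof}
We use the original coordinates, and write $\bar U$ for $U_1$ in them. Constants in this proof are deterministic. Let $K(\tau,x)$ be the constant of Lemma \ref{lem-shape} for the time window $[t-\tau,t]$, with spatial origin $x$.

Let $\tau\geq2$, $\tau'\in\{\tau/2,\tau\}$ and $|x'-x|\le\tau^{2/3}$. Apply Lemma \ref{lem-comp} from time $t-\tau$, with $f_1=0$ and
\[
f_0=\min\big\{e^{\bar U(t-\tau,x)},\ e^{-\beta_1\tau'-CK(\tau,x)^2\tau^{1/3}}\big\}1_{[x,x+1]} .
\]
By \eqref{eq-gauss} we may take $m=1/\tau$. Together with \eqref{eq-shape} this gives
\[
\bar U(t-\tau+\tau',x')\ge\min\{\bar U(t-\tau,x)+\beta_1\tau',0\}-C_2K(\tau,x)^2\tau^{1/3}.
\]
Call $(\tau,x)$ \emph{good} if $C_2K(\tau,x)^2\le\tau^{1/3}$. For good $(\tau,x)$ with $\tau$ large,
\begin{equation}\label{eq-recover}
\bar U(t-\tau,x)\ge-\beta_1\tau/2\quad\Longrightarrow\quad\bar U(t-\tau+\tau',x')\ge-\tau^{2/3}\ge-\beta_1\tau/4 .
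\end{equation}

Let $A_x$ be the event that $(2^j,x)$ is good for all $j\ge j_0$. By Lemma \ref{lem-shape}, $\P(A_x)\ge1/2$ for a large fixed $j_0$. Put $x_0=v^*(t-T)+y_t$. White noise is ergodic under spatial shifts. So, with probability tending to one, $A_{x'}$ occurs for some $x'\in[x_0,x_0+T^{2/3}]$, and $(T,x_0)$ is good.

This is uniform when the parameters depend on $t$. Indeed, $K(\tau,x)$ is bounded by a constant times the corresponding quantity for the standard field $h$ on a window of length $C\tau$, and good pairs may be defined using that bound.

Now apply \eqref{eq-recover} once with $\tau=T$ and $\tau'=T/2$ to move from $x_0$ to $x'$. Then apply it at $x'$ with $\tau=T/2,T/4,\dots,2^{j_0}$, taking $\tau'=\tau/2$ except at the last step, where $\tau'=\tau$. We obtain $u_1\ge\delta_0:=\exp(-2^{2j_0/3})$ at time $t$ and position $x'$.
\end{proof}

\section{Proofs of the main results}

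\subsection{Two types}

\begin{proof}[Proof of Theorem \ref{thm-window}]
We use the coupling of Section \ref{sec-coupling} and put $a_3=t^{1/3}D$. In case (i) the fields $\cH_1,\cH_2$ are independent. In case (iii), \eqref{eq-product} gives $D=0$ for large $t$, and we realize the limit as
\begin{equation}\label{eq-Xi3}
\Xi=\theta_1^{-1}\Big(\sup_z\cW_1(p^*,z)+\sup_z\cW_2(1-p^*,z)\Big).
\end{equation}
The two terms come from the noises on the time intervals $[(1-p^*)t,t]$ and $[0,(1-p^*)t]$. They are therefore independent, whatever the correlation of $\xi_1$ and $\xi_2$. By Lemma \ref{lem-laws}, $\Xi$ has the stated law.

In each case $\Xi$ is a supremum of expressions
\begin{equation}\label{eq-config}
\frac{\cW_1(r_1,z_1)}{\theta_1}+\frac{\cW_2(r_2,z_2)}{\theta_2}-\frac{P}{\theta_1},\qquad r_1+r_2=1 .
\end{equation}
Here $P=\alpha_3x$ in cases (i) and (ii), and $P=0$ in case (iii). In case (ii) we put $(r_{3-i},z_{3-i})=(0,0)$. We have $\Xi<\infty$ by \eqref{eq-limit-shape}. In cases (i) and (ii), take $x=0$ and $r_i=1$; shear invariance and Lemma \ref{lem-laws} show that $\Xi>-\infty$.

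\textbf{Upper bound.} By Proposition \ref{prop-upper} it suffices to show that $\limsup t^{-1/3}S^t\le\Xi$. Consider a subsequence along which $t^{-1/3}S^t$ is bounded below, and take near-maximizers in \eqref{eq-S}.

For the chain $(1,2)$, let $t^{2/3}x^t$ be the position of the junction $p_1$. Let $(r_i^t,z_i^t)$ be its scaled coordinates for type $i$. Then
\begin{equation}\label{eq-junction}
r_1^t+r_2^t=1,\qquad x^t=z_1^t+a_1r_1^t=z_2^t+a_2r_2^t\ge-t^{-1/6}.
\end{equation}
The one-element chain is the case $r_2^t=0$, $x^t\to0$, with the type $2$ term absent.

By Lemma \ref{lem-limsup}(i) both $z_i^t$ are bounded, so we may assume that $(r_i^t,z_i^t)\to(r_i,z_i)$. In cases (i) and (ii), $x^t$ then converges to some $x\ge0$, and the penalty in \eqref{eq-S} satisfies
\[
\liminf a_3(x^t-t^{-1/6})_+\ge\alpha_3x .
\]
In case (ii), \eqref{eq-junction} forces $r_{3-i}=0$, so the corresponding $\cW$ term is at most $0$. In case (iii) it gives
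\begin{equation}\label{eq-time}
r_1^t=\frac{a_2+z_2^t-z_1^t}{a_1+a_2}\longrightarrow p^* .
\end{equation}
In all three cases Lemma \ref{lem-limsup}(ii) bounds the upper limit by $\Xi$.

\textbf{Lower bound.} Fix $y\in\R$ and $\eta>0$. Define $\Xi^\eta$ as $\Xi$, with $\cW_i^\eta$ in place of $\cW_i$. By translation invariance, $\Xi^\eta$ and $\Xi$ have the same law. Let $T$ be the power of two in $[\eta^{1/10}t^{1/3},2\eta^{1/10}t^{1/3})$. We claim that on $\{\Xi^\eta>y\}$, if $\eta\le\eta_0(K,y)$, then for large $t$
\begin{equation}\label{eq-claim}
U_1(t-T,yt^{1/3})\ge-C(K,y)\,\eta^{1/5}t^{1/3}.
\end{equation}

Choose a configuration in \eqref{eq-config}, for the $\cW_i^\eta$, whose value exceeds $y$. Put $w_i=\cW_i^\eta(r_i,z_i)$. By \eqref{eq-limit-shape}, $w_i\le C$. Hence $|w_1|,|w_2|,P\le C(K,y)$, uniformly in $\eta$.

First suppose that we are in case (i) or (ii), that $x=0$, and that one of $r_1,r_2$ vanishes. Then the other type $i$ has $r_i=1$ and $w_i>\theta_iy$. Apply Lemma \ref{lem-good}(ii) and Proposition \ref{prop-lower} to this type, starting from $(1,0)$. If $i=1$, end at $(t-T,yt^{1/3})$. If $i=2$, end three time units earlier and use Lemma \ref{lem-good}(iii). This gives \eqref{eq-claim}.

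In all other situations we choose a solution of \eqref{eq-junction} as follows.
\begin{itemize}
\item In case (i), where now $0<r_1<1$, take $r_1^t=r_1$ and $x^t=x$.
\item In case (ii), where now $x>0$, take $x^t=x$ and $r_{3-i}^t=x/a_{3-i}$.
\item In case (iii), take $z_1^t=z_1$, $z_2^t=z_2$, and $r_1^t$ from \eqref{eq-time}.
\end{itemize}
Then $(r_i^t,z_i^t)\to(r_i,z_i)$ for both types, $x^t\ge0$ for large $t$, and $a_3x^t\to P$. If $r_i=0$, then $z_i^t=0$. In that event $r_i^t$ is at least a positive multiple of $t^{-1/3}$, because $a_1,a_2=O(t^{1/3})$. So the extra hypothesis of Proposition \ref{prop-lower} holds in the applications below.

Put $X=x^tt^{2/3}+w_2t^{1/3}/\theta_2$, so that $\theta_2X\ge w_2t^{1/3}$. Apply Proposition \ref{prop-lower} to type $2$, from $(1,0)$ to $(r_2^tt,X)$. We obtain
\[
F_2(r_2^tt,X)\ge(w_2-C\eta^{1/5})t^{1/3},
\]
that is, $U_2(r_2^tt,X)\ge-\theta_2x^tt^{2/3}-C\eta^{1/5}t^{1/3}$. Lemma \ref{lem-good}(iii) then gives
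\[
F_1(r_2^tt+3,X)\ge\Big(\frac{\theta_1}{\theta_2}w_2-P-C\eta^{1/5}\Big)t^{1/3}.
\]
Apply Proposition \ref{prop-lower} to type $1$, from this point to $(t-T,yt^{1/3})$. Since $w_1+\theta_1w_2/\theta_2-P>\theta_1y$, we obtain \eqref{eq-claim}.

After decreasing $\eta_0(K,y)$, the right side of \eqref{eq-claim} is at least $-\beta_1T/2$. Lemma \ref{lem-recover} therefore gives
\[
\liminf_{t\to\infty}\P\big(M_t-v^*t\ge(y-2v^*\eta^{1/10})t^{1/3}\big)\ge\P(\Xi>y)-\P(\eta>\eta_0(K,y)).
\]
Letting $\eta\downarrow0$ and using the upper bound proves convergence in law.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-fixed}]
For fixed parameters, each of $\alpha_1,\alpha_2,\alpha_3$ is $0$ or $\infty$, according as $d_1,d_2,D$ vanishes or not. Insert these values in Theorem \ref{thm-window} and use Lemma \ref{lem-laws}.
\end{proof}

\subsection{Any number of types}

\begin{proof}[Proof of Theorem \ref{thm-many}]
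If $(i,i)$ is critical, then $(v^*)^2=2\beta_i\sigma_i^2$. If $(i,j)$ is critical and $\sigma_i\ne\sigma_j$, then
\[
(v^*)^2=\frac{(\beta_i\sigma_j^2-\beta_j\sigma_i^2)^2}{2(\beta_i-\beta_j)(\sigma_j^2-\sigma_i^2)} .
\]
Different pairs give different rational functions of the parameters. This proves the first assertion.

Let $(i,j)$ be the only critical pair. For each $l$ put
\[
\underline\theta_l=\max_{m\preceq l}\theta_m^-(v^*),\qquad\bar\theta_l=\min_{m\succeq l}\theta_m^+(v^*),\qquad\theta_l=\tfrac12(\underline\theta_l+\bar\theta_l).
\]
Then \eqref{eq-theta} holds and $\theta_i=\theta_j=\theta$.

For $l\notin\{i,j\}$ we have $\gamma_l>0$. This is clear if $\underline\theta_l<\bar\theta_l$. Otherwise $i\preceq l\preceq j$ and $\theta_l=\theta$, and $\gamma_l=0$ would make $(l,j)$ or $(i,l)$ critical. So only $i$ and $j$ are active. If $i=j$, then $d_i=0$ and we declare this type outgoing. If $i\ne j$, then $d_i,d_j>0$, type $j$ is outgoing and type $i$ is returning.

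\textbf{Upper bound.} Take a near-maximizer for $S^t$ with value at least $-Ct^{1/3}$, and drop the penalties. By \eqref{eq-crude-h} every term is at most $Ct^{2/5}$, so every term is also at least $-Ct^{2/5}$. By \eqref{eq-G}, each inactive piece then has duration and displacement $O(t^{2/5})$. By \eqref{eq-crude-h} it contributes at most
\[
Ct^{2/45}\omega_t(Ct^{2/5})=o(t^{1/3}).
\]
It also changes all scaled coordinates by $o(1)$.

If $i=j$, the active piece thus joins points converging to $(0,0)$ and $(1,0)$. Lemma \ref{lem-limsup} gives the bound $\cW_i(1,0)/\theta$.

If $i\ne j$, both active types must occur in the chain. A single one would have $|z|\to\infty$ at one end, which Lemma \ref{lem-limsup}(i) excludes. The two active pieces satisfy \eqref{eq-junction} up to errors $O(t^{-3/5})$ in the first equation and $o(1)$ in the second. Hence the limit in \eqref{eq-time} holds with $p^*=d_j/(d_i+d_j)$. Lemma \ref{lem-limsup} gives the bound \eqref{eq-Xi3} with $(1,2)$ replaced by $(i,j)$.

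\textbf{Lower bound.} Use the construction in the proof of Theorem \ref{thm-window}: the one with a single piece if $i=j$, and that of case (iii) if $i\ne j$. At most $k$ applications of Lemma \ref{lem-good}(iii) pass from type $j$ to type $i$ at the junction. At most $k$ more pass from type $i$ to type $1$ at the end. They take time $O(1)$ and cost $O(\log t)$, so \eqref{eq-claim} still holds. Lemmas \ref{lem-recover} and \ref{lem-laws} complete the proof.
\end{proof}

\appendix

\section{Proof of Lemma \ref{lem-shape}}\label{app-A}

The chaining follows the method used for last passage percolation in \cite{BSS}; compare the shape bound for $\cL$ in \cite{DOV}. Averaging $h$ over unit intervals replaces superadditivity.

By scaling it suffices to treat $h$. Times now range over $[-2T,3T]$. Write $\omega=\omega_T$ and
\[
\langle p,q\rangle=\big(1+(|x|+|y|)T^{-2/3}\big)^{1/30}.
\]
The letter $K$ denotes random variables $\ge1$, changing from line to line, whose moments are bounded uniformly in $T$.

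\textbf{Step 1: short times and grid points.} By (H1) and summation over boxes,
\[
\E\sup_{\tau\le4}\,(1+T+|x|+|y|)^{-C}e^{|h(p;q)|}\le C .
\]
Since $\omega\ge T^{1/30}$, this gives
\begin{equation}\label{eq-A1}
|h(p;q)|\le K\omega(\tau)\langle p,q\rangle\qquad\text{for }\tau\le4 .
\end{equation}

Let $\mathbb G_j=2^j\mathbb Z\times2^{2j/3}\mathbb Z$ for $1\le2^j\le5T$. A pair $(p,q)$ has \emph{level $j$} if $p,q\in\mathbb G_j\cup\mathbb G_{j+1}$ and $2^j\le\tau\le2^{j+3}$. Put
\[
\bar h(p;q)=\int_0^1\!\!\int_0^1h(p+a;q+a')\dif a\dif a' .
\]
By (H1), (H2) and Minkowski's inequality, the moments of $2^{-j/3}\bar h(p;q)$ are bounded uniformly over pairs of level $j$. At most $C4^m(T/2^j)^{7/3}$ such pairs have $|x|,|y|\le2^mT^{2/3}$. Note that $\omega(2^j)=2^{j/3}(T/2^j)^{1/30}$. Summing a sufficiently high moment over all pairs gives
\begin{equation}\label{eq-A2}
|\bar h(p;q)|\le K\omega(2^j)\langle p,q\rangle\qquad\text{for all $j$ and all pairs of level }j .
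\end{equation}

\textbf{Step 2: the lower bound.} Let $p_0,\dots,p_n$ have time gaps $\tau_l\ge1$. Suppose that each interior $p_l$ is within horizontal distance $C(\tau_l\wedge\tau_{l+1})^{2/3}$ of the segment $p_0p_n$. On the unit intervals at these points, the joint density of the Brownian bridge is at least $\exp(-C\sum_l\tau_l^{1/3})$. The Chapman--Kolmogorov equation gives, with $a_0=a_n=0$,
\begin{equation}\label{eq-A3}
e^{h(p_0;p_n)}\ge e^{-C\sum_l\tau_l^{1/3}}\int_{[0,1]^{n-1}}\exp\Big(\sum_lh(p_{l-1}+a_{l-1};p_l+a_l)\Big)\dif\mathbf a .
\end{equation}

Let $2^{J+2}\le\tau<2^{J+3}$ with $J\ge0$. For $0\le j\le J$, take the multiple of $2^j$ in $[s+2^j,s+2^{j+1})$ and the one in $(s'-2^{j+1},s'-2^j]$. At each of these times take the point of $\mathbb G_j$ nearest to the segment $pq$. This gives a chain from $p$ to $q$. Its first and last gaps lie in $[1,2)$, and the rest consists of at most two pairs of each level $j\le J$. Jensen's inequality in \eqref{eq-A3}, together with \eqref{eq-A1} and \eqref{eq-A2}, yields
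\begin{equation}\label{eq-A4}
h(p;q)\ge-K\omega(\tau)\langle p,q\rangle .
\end{equation}

\textbf{Step 3: the upper bound.} Let $p,q$ have times in $[0,T]$, with $2^j\le\tau<2^{j+1}$ and $j\ge0$. Choose $p^-,q^+\in\mathbb G_j$ nearest to the line through $p$ and $q$, with times in $(s-2^{j+1},s-2^j]$ and $[s'+2^j,s'+2^{j+1})$. They form a pair of level $j$.

Apply \eqref{eq-A3} to the points $p^-+c$, $p$, $q$, $q^++c'$. Bound the two outer terms by \eqref{eq-A4}, take logarithms, and average over $c,c'\in[0,1]$. By \eqref{eq-A2},
\begin{equation}\label{eq-A5}
\log\int_0^1\!\!\int_0^1e^{h(p+a;q+a')}\dif a\dif a'\le K\omega(\tau)\langle p,q\rangle .
\end{equation}

Finally let $\tau\ge4$, and expand $e^{h(p;q)}$ at the times $s+1$ and $s'-1$. The deviations $(a,a')$ of the Brownian bridge from the segment $pq$ at these times have density at most $Ce^{-(a^2+a'^2)/2}$. Use \eqref{eq-A1} for the two short pieces, and \eqref{eq-A5} on each unit square for the middle piece. This gives
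\[
e^{h(p;q)}\le e^{K\omega(\tau)\langle p,q\rangle}\sum_{a,a'\in\mathbb Z}\exp\Big\{-\frac{a^2+a'^2}4+K\omega(\tau)T^{-2/3}(|a|+|a'|)\Big\}.
\]
Since $\omega(\tau)\le T^{1/3}$, the sum is at most $e^{CK^2}$. This completes the proof. \qed

\section{Proof of Lemma \ref{lem-laws}}\label{app-B}

By scaling we may replace $\cH_i$ by $\cL$ and $g_i$ by $1$. The case $\alpha_i=\infty$ is Johansson's identity $\sup_z\cL(0,0;1,z)\overset{law}=2^{-2/3}\chi_1$ \cite{Joh03}, combined with the scale invariance of $\cL$. Let $\alpha_i=0$.

Consider last passage percolation on $\mathbb Z^2$ with independent rate one exponential weights. Let $\cL_n$ be its passage times in the usual KPZ scaling. Let $\cL_n'$ be the same for paths confined to $\{(m,m'):m\ge m'\}$. We use the following results.
\begin{itemize}
\item $\cL_n\to\cL$ locally uniformly in law, together with geodesics \cite{DV}.
\item $\cL_n'$ converges locally uniformly in law, up to and including the boundary, to a continuous field $\cL'$. This field satisfies the reverse triangle inequality and a parabolic bound like \eqref{eq-limit-shape}. It has nonnegative geodesics between all pairs of points \cite[Section 1.1]{DZ}.
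\item $\cL'(0,0;1,0)\overset{law}=\chi_4$ \cite{BBCS}.
\item The confined passage time from $(1,1)$ to the line $m+m'=2n+1$ has the law of the unconfined passage time from $(1,1)$ to $(n,n+1)$. This identity goes back to \cite{BR}. For exponential weights it is the zero temperature limit of the main theorem of \cite{BW}.
\end{itemize}

In the last item the rescaled unconfined time converges to $\chi_2$ \cite{Joh00}. Confined passage times are at most the unconfined ones. So the standard parabolic decay estimates for the latter \cite[Section 4]{BGZ} show that endpoints with $z>R$ are negligible as $R\to\infty$, uniformly in $n$. Therefore
\[
\sup_{z\ge0}\cL'(0,0;1,z)\overset{law}=\chi_2 .
\]

It remains to compare $\cL'$ with $\cW$, a description anticipated in \cite{DZ}. Take a joint subsequential limit $(\cL,\cL')$, with almost sure convergence. Since $\cL'\le\cL$, following a geodesic of $\cL'$ gives
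\[
\cL'(0,0;1,z)\le\cW(1,z).
\]

Conversely, let $\pi\ge\eta>0$ be a continuous path on $[0,1]$. For a fine enough partition, \eqref{eq-limit-shape} shows that all $\cL$-geodesics between consecutive points of $\pi$ stay above $\eta/2$. For large $n$ the corresponding discrete geodesics do not meet the boundary. Hence $\cL'=\cL$ on these pairs, and $\cL'(0,\pi(0);1,\pi(1))\ge|\pi|$. It follows that
\[
\cL'(0,\eta;1,z+\eta)\ge\cW^\eta(1,z)\qquad\text{for all }z\ge0 .
\]

The process $\cW^\eta$ has the law of $\cW$. Let $\eta\downarrow0$, using the continuity and parabolic decay of $\cL'$. The two inequalities then show that $\cW(1,0)$ and $\sup_{z\ge0}\cW(1,z)$ have the laws of $\cL'(0,0;1,0)$ and $\sup_{z\ge0}\cL'(0,0;1,z)$, respectively. \qed

\end{document}
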